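\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Cent}{Cent}
\DeclareMathOperator{\bary}{bar}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CAT}{\mathrm{CAT}}
\newcommand{\gen}[1]{\langle #1\rangle}

\title{A product theorem in nonpositive curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that approximate subgroups of $\CAT(0)$ groups are abelian up to polynomial error: a finite set $A$ with $|A^3|\le K|A|$, $K\ge2$, lies in $K^C$ cosets of an abelian subgroup. The same holds for discrete groups of hyperbolic isometries of a Hadamard manifold, with $C$ depending only on the dimension. As a consequence, $|A^3|\ge |A|^{1+\delta(n)}$ for every finite symmetric generating set of the fundamental group of a closed nonpositively curved $n$-manifold without Euclidean factor.
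\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a group acting by isometries on a space $X$, and assume that one of the following holds.
\begin{enumerate}
\item[(a)] $X$ is a proper $\CAT(0)$ space, and the action is proper and cocompact.
\item[(b)] $X$ is an $n$-dimensional Hadamard manifold, $G<\Isom(X)$ is discrete, and every nontrivial element of $G$ is hyperbolic.
\end{enumerate}
In (b) the curvature is nonpositive and otherwise arbitrary. We show that a finite subset of $G$ grows under multiplication unless it is nearly abelian.

\begin{theorem}\label{thm:main}
There is a constant $C=C(X,G)$ such that, for $K\ge2$, every finite set $A\subset G$ with $|A^3|\le K|A|$ is covered by at most $K^C$ left cosets of an abelian subgroup of $G$. In case {\rm(b)}, $C$ depends only on $n$.
\end{theorem}

The proof also gives an analogue of Helfgott's product theorem. Symmetric sets are always finite and contain the identity.

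\begin{theorem}\label{thm:product}
There is $\delta=\delta(X,G)>0$ with the following property. Let $A\subset G$ be symmetric. Suppose that $\gen A$ is infinite and commensurates none of its subgroups isomorphic to $\Z^k$, $k\ge1$. Then $|A^3|\ge|A|^{1+\delta}$. In case {\rm(b)}, $\delta$ depends only on $n$.
\end{theorem}

\begin{corollary}\label{cor:manifolds}
Let $M$ be a closed Riemannian $n$-manifold of nonpositive curvature, and let $A\subset\pi_1(M)$ be symmetric. Suppose either that $A$ generates $\pi_1(M)$ and $\widetilde M$ has no Euclidean de Rham factor, or that the curvature is negative and $\gen A$ is not cyclic. Then, with $\delta=\delta(n)>0$,
\[
|A^{3^j}|\ge|A|^{(1+\delta)^j}\quad\text{for all }j\ge0 .
\]
\end{corollary}

These statements carry part of the quantitative Tits alternative over to nonpositive curvature. For curvature in $[-\kappa^2,-1]$, Dey, Kapovich and Liu \cite{DKL} found free subgroups generated by words of length bounded in terms of $n$ and $\kappa$. Uniform exponential growth in that setting is due to Besson, Courtois and Gallot \cite{BCG}; see also \cite{BF}. Product theorems are known for free groups \cite{Ra}, for hyperbolic groups \cite{DS}, and for subgroups of mapping class groups and right-angled Artin groups \cite{Ke}. All of these results use hyperbolicity. For general $\CAT(0)$ groups even the finiteness of torsion subgroups is recent \cite{HIJKW}.

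For linear groups there is a second method, based on algebraic geometry and developed by Helfgott \cite{He}, Breuillard--Green--Tao \cite{BGT1} and Pyber--Szab\'o \cite{PS}. It gives Theorem \ref{thm:main} for cocompact lattices in semisimple Lie groups. For arbitrary groups, \cite{BGT2} gives a virtually nilpotent subgroup, but no polynomial bound on the number of cosets. As far as we know, Theorems \ref{thm:main} and \ref{thm:product} are new for general $\CAT(0)$ groups and for closed nonpositively curved manifolds. The independence of the pinching also appears to be new in negative curvature.

\medskip
Our proof replaces ping-pong with Gromov's topological overlap theorem \cite{Gr}. It has three steps.

{\bf Step 1.} Count the elements of a set of small tripling that move a best possible base point by at most $r$. This count cannot jump as $r$ varies (Section \ref{sec:step1}).

{\bf Step 2.} Elements that barely move the vertices of a simplex barely move the whole simplex. Together with Step 1, this produces ever smaller approximately normal subsets, and hence elements with large centralizers (Section \ref{sec:step2}).

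{\bf Step 3.} The flat torus theorem assembles these elements into an abelian subgroup (Section \ref{sec:step3}).

\begin{remark}
1. We do not prove the Tits alternative or uniform exponential growth. Corollary \ref{cor:manifolds} gives uniform growth $\exp(k^\alpha)$ of balls, for some $\alpha(n)>0$ that we do not compute.

2. Heisenberg cusp groups show that Theorem \ref{thm:main} fails if parabolic elements are allowed. The group $\Z\times F_2$ shows that Theorem \ref{thm:product} needs a hypothesis on abelian subgroups.

3. Several devices are borrowed. Barycenters are used for growth in \cite{BCG}. That small elements have few conjugates is the idea behind the theorems of Jordan and Bieberbach; compare \cite{BGT2}. The dimension of a sequence of sets is Hrushovski's \cite{Hr}, and the pigeonhole argument ending Proposition \ref{prop:descent} is modelled on Sanders \cite{Sa}.
\end{remark}

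\section{Definitions and notation}

An element $g$ \emph{moves} a set $W\subset X$ \emph{by at most} $r$ if $d(x,gx)\le r$ for all $x\in W$. For a symmetric set $N\subset G$ put
\[
N(W,r)=\{t\in N^2: t\text{ moves $W$ by at most }r\},\qquad
\Phi_N(r)=\max_{y\in X}|N(y,r)| .
\]
The set $N(W,r)$ is symmetric. For a finite set $Y\subset G$ and a subgroup $H$, we write $[Y:H]$ for the number of left cosets of $H$ that meet $Y$. Centralizers in $G$ are denoted by $\Cent(\cdot)$. An element $g$ \emph{commensurates} $H$ if $H\cap gHg^{-1}$ has finite index in $H$ and in $gHg^{-1}$.

From Section \ref{sec:step2} on we work with sequences $(X_i,G_i)$ for which the integer $n$ of Lemma \ref{lem:P} is fixed. Let $\omega$ be a nonprincipal ultrafilter. Points, elements, subsets, subgroups and numbers then stand for sequences of such objects. Operations are performed termwise, and relations are required for $\omega$-almost all $i$. An estimate that holds for every element of a finite set holds uniformly on that set, because one can take the worst element for each $i$.

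Given a reference set $A$ with $\lim_\omega|A_i|=\infty$, define the \emph{dimension} of a positive number $u$ and of a finite set $Y$ by
\[
\dim u=\lim_\omega\frac{\log u_i}{\log|A_i|},\qquad \dim Y=\dim|Y| .
\]
A \emph{near-group} is a symmetric set $N$ with $\dim N^3=\dim N<\infty$. An element $g$ \emph{almost normalizes} $N$ if $\dim NgN=\dim N$.

\section{Preliminary material}

\subsection{Properties common to the two cases}

\begin{lemma}\label{lem:P}
All elements of $G$ are semisimple, and there are an integer $n$ and a number $D\ge0$ such that:
\begin{enumerate}
\item[(P1)] every compact subset of $X$ has a continuous map to $\R^n$ with fibers of diameter at most $D$;
\item[(P2)] for every symmetric $N\subset G$ there is a positive $r\ge 6D$ with $\Phi_N(r)\le n$;
\item[(P3)] finite subgroups of $G$ have order at most $n$, and free abelian subgroups have rank at most $n$.
\end{enumerate}
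In case {\rm(b)} one can take $n=\dim X$ and $D=0$.
\end{lemma}

\begin{proof}
In case (b), $X$ is homeomorphic to $\R^n$. For (P2), take $r$ less than the translation lengths of the nontrivial elements of $N^2$. The group is torsion-free, and the rank bound follows from the flat torus theorem \cite[II.7.1]{BH}.

In case (a), the open unit balls around a maximal $1$-separated set cover $X$ with bounded multiplicity $m$. A partition of unity maps $X$ to the nerve with fibers of diameter at most $D=2$. Finite subcomplexes of the nerve embed in $\R^{2m-1}$, which gives (P1). Properness and cocompactness give (P2) and bound the dimension of flats. The remaining claims follow from \cite[II.2.8, II.6.10, II.7.1]{BH}. Take $n$ larger than all these bounds.
\end{proof}

From now on, $c$ and $C$ denote positive constants that depend only on $n$ and may change from line to line.

\subsection{Product sets}

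We use two lemmas of Ruzsa; see \cite{Ta}. Let $N$ be symmetric and let $U,W,Y$ be finite. The \emph{triangle inequality} is $|N|\,|UW|\le|UN|\,|NW|$. The \emph{covering lemma} says that if $|YN|\le L|N|$, then $Y\subset Y_0N^2$ for some $Y_0\subset Y$ with $|Y_0|\le L$.

By the triangle inequality, $|N^3|\le K|N|$ implies $|N^k|\le K^{k-2}|N|$ for $k\ge3$. It also shows that, for a near-group $N$, the class of sets $Y$ with $\dim NYN=\dim N$ is closed under products. This class contains $N$ and is closed under inversion. In particular, the elements that almost normalize $N$ form a group.

Counting cosets gives
\begin{equation}\label{eq:index}
\begin{gathered}
|N|\le[N:H]\,|N^2\cap H|,\qquad [Y:H]\,|U\cap H|\le|YU|,\\
[Y:H\cap H']\le[Y:H]\,[Y:H'] .
\end{gathered}
\end{equation}
Hence, if $|N^3|\le K|N|$, then
\begin{equation}\label{eq:sub}
|N^k\cap H|\le K^{k-1}|N^2\cap H|\qquad(k\ge2).
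\end{equation}

\begin{lemma}\label{lem:count}
If $N$ is symmetric, $|YN|\le L|N|$, and every element of $Y$ moves $W$ by at most $r$, then $|Y|\le L\,|N(W,2r)|$.
\end{lemma}

\begin{proof}
Take $Y_0$ from the covering lemma. For $g\in Y_0$, the set $g^{-1}(Y\cap gN^2)$ lies in $N(W,2r)$.
\end{proof}

\subsection{Barycentric simplices}

A finitely supported probability measure $\mu$ on $X$ has a barycenter $\bary(\mu)$, the minimum point of $\int d(\cdot,x)^2\,d\mu(x)$. The map $\bary$ is equivariant, and it is $1$-Lipschitz for the Wasserstein distance $W_1$ \cite[Theorem 6.3]{St}. Let $\sigma(x_0,\dots,x_n)$ be the set of barycenters of the probability measures on $\{x_0,\dots,x_n\}$. The Lipschitz property has two consequences.
\begin{enumerate}
\item[(S1)] An isometry that moves the vertices by at most $r$ moves the whole simplex $\sigma$ by at most $r$.
\item[(S2)] If the vertex set has diameter at most $R$ and $0<\rho\le R$, then $\sigma$ is a union of at most $C(R/\rho)^n$ sets of diameter at most $\rho$.
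\end{enumerate}

\begin{theorem}[Gromov \cite{Gr}; see also \cite{Ka}]\label{thm:gromov}
For every continuous map from a simplex with $m\ge C$ vertices to $\R^n$, some point of $\R^n$ lies in the images of at least $c\binom m{n+1}$ of the $n$-dimensional faces.
\end{theorem}

\begin{lemma}\label{lem:select}
Let $Q\subset G$ be symmetric and $y\in X$. There are a point $z\in X$, elements $g_0,\dots,g_n\in Q^2$ and a set $E\subset Q$ with
\[
|E|\ge c\,|Q|\,\bigl(|Q|/|Q^2|\bigr)^{n+1},
\]
such that $Ez$ lies in the closed $D$-neighborhood of $\sigma(g_0y,\dots,g_ny)$.
\end{lemma}

\begin{proof}
Map the simplex with vertex set $Q$ to $X$, sending weights $(w_q)$ to the barycenter of the points $qy$ with these weights. Compose with the map in (P1) and apply Theorem \ref{thm:gromov}. This gives a point $z\in X$ within distance $D$ of $\sigma(q_0y,\dots,q_ny)$ for at least $c|Q|^{n+1}$ tuples $(q_j)\in Q^{n+1}$. (If $|Q|<C$, take $z=y$.)

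For each $b\in Q$, the point $bz$ is therefore within $D$ of $\sigma(g_0y,\dots,g_ny)$ for at least $c|Q|^{n+1}$ tuples $(g_j)=(bq_j)$ with entries in $Q^2$. There are $|Q^2|^{n+1}$ such tuples in all, so one of them works for the required number of elements $b$.
\end{proof}

\subsection{Abelian and linear groups}

We need two consequences of the flat torus theorem \cite[II.7.1]{BH}.

\begin{lemma}\label{lem:flat}
Let $H<G$ be finitely generated and abelian, with torsion subgroup $F$.
\begin{enumerate}
\item There is a homomorphism $\tau:\Cent(H)\to\R^k$ with $H\cap\ker\tau=F$.
\item Suppose $H\cong\Z^k$, and let $\Gamma>H$ be a subgroup commensurating $H$. Then $\Gamma$ preserves a closed convex set $\R^k\times Y\subset X$ and its splitting. The resulting homomorphism $\pi:\Gamma\to\Isom(\R^k)$ maps $H$ injectively to translations.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Write $H=F\times\Z^k$. The minimal set of $\Z^k$ splits as $\R^k\times Y$, and $\Z^k$ acts on the first factor as a lattice of translations. The centralizer preserves the splitting and commutes with this lattice, so it too acts on $\R^k$ by translations.

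(2) Compare \cite{HP}. Let $P$ be a flat on which $H$ acts as a lattice. For $g\in\Gamma$, the group $H\cap gHg^{-1}$ acts cocompactly on $P$ and on $gP$. So these flats are at finite Hausdorff distance, and hence parallel. The union of all flats parallel to $P$ is the required product.
\end{proof}

\begin{theorem}[Breuillard--Green--Tao {\cite[Theorem 2.5]{BGT1}}]\label{thm:linear}
Let $S\subset \mathrm{GL}_{n+1}(\mathbb C)$ be symmetric, and suppose that $S^2$ is covered by $K\ge2$ left translates of $S$. Then $S$ is covered by at most $K^C$ left cosets of a nilpotent subgroup.
\end{theorem}

We will apply this only to isometries of a Euclidean space.

\section{Step 1: Counting elements of small displacement}\label{sec:step1}

At a fixed base point, the number of elements of displacement at most $r$ can increase abruptly with $r$. In this section we show that this does not happen once the base point is optimized at each scale. Lemma \ref{lem:select} bounds the increase over many consecutive scales by a fixed multiple of the increase at the next one, and that inequality improves itself.

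\begin{proposition}\label{prop:nojump}
Let $N\subset G$ be symmetric, with $|N^3|\le K|N|$ and $K\ge2$. Then $\Phi_N(4r)\le K^C\,\Phi_N(r)$ for every positive $r\ge6D$.
\end{proposition}

\begin{proof}
Put $\varphi_j=\log\Phi_N(4^jr)$ and $e_j=\varphi_{j+1}-\varphi_j\ge0$. We first show that
\begin{equation}\label{eq:self}
\varphi_k-\varphi_j\le(n+1)e_k+C(k-j)\log K\qquad(0\le j<k).
\end{equation}

Let $R=4^kr$. Choose $y$ so that $Q=N(y,R)$ has $\Phi_N(R)$ elements. The set $Q^2$ lies in $N^4$ and moves $y$ by at most $2R$. Since $|N^5|\le K^3|N|$, Lemma \ref{lem:count} gives
\[
|Q^2|\le K^3\Phi_N(4R)=K^3e^{e_k}|Q| .
\]
Apply Lemma \ref{lem:select} to $Q$ and $y$. The vertex set of the resulting simplex has diameter at most $4R$. By (S2) with $\rho=4^jr/6\ge D$, there is $E'\subset E$ such that $E'z$ has diameter at most $\rho+2D\le3\rho$ and
\[
|E'|\ge c\,4^{-n(k-j)}\,(K^3e^{e_k})^{-(n+1)}\,e^{\varphi_k}.
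\]
For $b\in E'$, the set $b^{-1}E'\subset N^4$ moves $z$ by at most $3\rho$. So Lemma \ref{lem:count} gives $|E'|\le K^3\Phi_N(6\rho)=K^3e^{\varphi_j}$. Comparing the two bounds proves \eqref{eq:self}.

The sequence $\varphi_j$ is eventually constant, so there is a largest increment $M=e_j$. Put $m=2(n+1)^2$ and $L=Cm\log K$. For $j<k\le j+m$, inequality \eqref{eq:self} gives $M\le(n+1)e_k+L$. Sum over these $k$ and use \eqref{eq:self} once more:
\[
m(M-L)\le(n+1)(\varphi_{j+m+1}-\varphi_{j+1})\le(n+1)\bigl((n+1)M+L\bigr).
\]
Hence $M\le3L$. In particular $e_0\le C\log K$.
\end{proof}

\section{Step 2: Elements with large centralizers}\label{sec:step2}

Call $(B,N)$ a \emph{normal pair} if $B$ and $N$ are near-groups, $\dim B=1$, $\dim N>0$, and every element of $B$ almost normalizes $N$. Our aim is to shrink $N$ by a definite proportion while keeping $B$ of full dimension. The new $N$ will consist of the elements that barely move a large part of a $B$-orbit. Convexity shows that there are many such elements, and the choice of scale ensures that there are not too many.

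\begin{proposition}\label{prop:descent}
For every normal pair $(B,N)$ there is a normal pair $(B',N')$ with $B'\subset B^2$, $N'\subset N^2$ and
\[
\dim N'\le\Bigl(1-\frac1{2n+2}\Bigr)\dim N .
\]
\end{proposition}

\begin{proof}
Put $\nu=\dim N$, $\xi=\nu/(2n+2)$ and $K=\max(2,|N^3|/|N|)$, so that $\dim K=0$. By (P2), $\Phi_N$ has dimension $0$ at some positive scale $\ge6D$, and it equals $|N^2|$ at large scales. By Proposition \ref{prop:nojump}, there is therefore a positive $r\ge6D$ with
\begin{equation}\label{eq:scale}
\dim\Phi_N(r)=\nu-\xi .
\end{equation}
Choose $y$ so that $M=N(y,r)$ has this dimension.

\medskip
(i) \emph{For all $g_0,\dots,g_n\in B^2$, we have $\dim N(\{g_0y,\dots,g_ny\},4r)\ge\nu/2$.}

Each $g_j$ almost normalizes $N$, so $\dim Ng_jM\le\nu$. By the covering lemma, $Ng_j$ is covered by left translates of $M^2$ whose number has dimension at most $\xi$. Thus $Ng_jy$ is covered by that many balls of radius $2r$. By the pigeonhole principle, there is $N_1\subset N$ with
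\[
\dim N_1\ge\nu-(n+1)\xi=\nu/2
\]
such that each $N_1g_jy$ has diameter at most $4r$. For $t\in N_1$, the set $t^{-1}N_1\subset N^2$ moves all the points $g_jy$ by at most $4r$.

\medskip
(ii) \emph{There are $z\in X$ and $E_0\subset B$ with $\dim E_0=1$ and $\dim N(E_0z,5r)\ge\nu/2$.}

Apply Lemma \ref{lem:select} to $B$ and $y$, and call the resulting set $E_0$. It has dimension $1$ because $\dim B^2=\dim B$. By (S1), the elements found in (i) move $E_0z$ by at most $4r+2D\le5r$.

\medskip
(iii) It remains to obtain a near-group that is almost normalized. Put $\alpha=|E_0|/(2|B^2|)$, so that $\alpha\le1/2$ and $\dim\alpha=0$. Define
\[
f(j)=\max\bigl\{\,|N(Ez,\,5\cdot6^jr)|\ :\ E\subset B,\ |E|\ge\alpha^{3^j}|B^2|\,\bigr\}.
\]
This function is nondecreasing. The sets $E$ are nonempty, so $f(j)\le\Phi_N(5\cdot6^jr)$.

Choose integers $J=(J_i)$ tending to infinity along $\omega$ so slowly that $\alpha^{3^J}$ and $K^J$ have dimension $0$. For $j\le J$, statement (ii), equation \eqref{eq:scale} and Proposition \ref{prop:nojump} give
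\[
\nu/2\le\dim f(j)\le\nu-\xi .
\]
Since $1\le f\le|N^2|$, some $j<J$ satisfies $f(j+1)\le|N^2|^{1/J}f(j)$. For this $j$ we have $\dim f(j+1)=\dim f(j)$.

Let $E$ realize $f(j)$. Put $\rho=5\cdot6^jr$ and $\beta=\alpha^{3^j}$, and define
\[
N'=N(Ez,\rho),\qquad B'=\{g\in B^2:|E\cap gE|\ge\beta^3|B^2|\}.
\]
Both sets are symmetric, and $\dim N'=\dim f(j)$ is in the required range.

The set $N'^3\subset N^6$ moves $Ez$ by at most $3\rho$. By Lemma \ref{lem:count},
\[
\dim N'^3\le\dim N(Ez,6\rho)\le\dim f(j+1)=\dim N' .
\]
So $N'$ is a near-group.

Next, $\sum_{g\in B^2}|E\cap gE|=|E|^2$. The terms with $g\notin B'$ contribute at most $\beta^3|B^2|^2\le|E|^2/2$, and every term is at most $|E|$. Hence $|B'|\ge|E|/2$. So $B'$ is a subset of $B^2$ of dimension $1$, and in particular a near-group.

Finally, let $g\in B'$ and $Y=N'gN'g^{-1}$. Then $Y$ moves $(E\cap gE)z$ by at most $2\rho$. Also $\dim YN=\nu$, because $g$ almost normalizes $N$. The set $E\cap gE$ is admissible in the definition of $f(j+1)$, so Lemma \ref{lem:count} gives
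\[
\dim N'gN'=\dim Y\le\dim f(j+1)=\dim N' .
\]
Thus $g$ almost normalizes $N'$.
\end{proof}

\begin{corollary}\label{cor:central}
Let $(B,N)$ be a normal pair, and let $F\subset G$ have at most $n$ elements. Then there is $t\in\gen N\setminus F$ with $\dim[B:\Cent(t)]=0$.
\end{corollary}

\begin{proof}
Fix $\eta>0$. Applying Proposition \ref{prop:descent} finitely many times, we get a normal pair $(B',N')$ with $\dim N'\le\eta$, contained in fixed powers of $B$ and $N$.

Let $b\in B'$. An element of $N'bN'$ has at most $|N'^2\cap bN'^2b^{-1}|$ representations $ubv$ with $u,v\in N'$. Therefore
\[
|N'^2\cap bN'^2b^{-1}|\ge|N'|^2/|N'bN'| .
\]
The right side has dimension $\dim N'>0$, uniformly in $b$, and discarding $F$ does not change this. By averaging, there is $t\in N'^2\setminus F$ such that $b^{-1}tb\in N'^2$ for a set of $b\in B'$ of dimension $1$. A subset of dimension at least $1-\eta$ gives one and the same conjugate. So $\dim(B'^2\cap\Cent(t))\ge1-\eta$, and \eqref{eq:index} yields $\dim[B:\Cent(t)]\le\eta$.

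Now choose, for each $i$, an element $t_i\in\gen{N_i}\setminus F_i$ minimizing $[B_i:\Cent(t_i)]$. It satisfies the last bound for every $\eta>0$.
\end{proof}

\section{Step 3: Abelian subgroups}\label{sec:step3}

We now collect commuting elements with large centralizers. Property (P3) forces this process to stop. The next lemma describes what must happen if it stops too early.

The lemma will be used twice, with two meanings of the word \emph{small}. We only need the small numbers to include the constants and to be closed under products and under passing to smaller numbers. Given a symmetric set $A$ with $|A^3|/|A|$ small, call a subgroup $H$ \emph{large} if $[A:H]$ is small. By \eqref{eq:index}, $H$ is large if and only if $|A|/|A^k\cap H|$ is small for some fixed $k$. The intersection of two large subgroups is large.

\begin{lemma}\label{lem:stop}
Suppose that $|A^3|/|A|$ is small and that no abelian subgroup is large. Then there are symmetric sets $B\subset A^2$ and $N\subset A^8$, and a finite subgroup $F$, such that:
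\begin{enumerate}
\item $|A|/|B|$, $|N^3|/|N|$ and $\max_{b\in B}|NbN|/|N|$ are small;
\item $|N|$ is not small;
\item no element of $\gen N\setminus F$ has a large centralizer.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the finitely generated abelian subgroups with large centralizer; the trivial group is one. By (P3), we can choose such a subgroup $H$ of maximal rank and, subject to this, with torsion subgroup $F$ of maximal order. Take $\tau:\Cent(H)\to\R^k$ from Lemma \ref{lem:flat}, and put
\[
B=A^2\cap\Cent(H),\qquad N=A^8\cap\ker\tau .
\]
We have $N^3\subset A^{24}\cap\ker\tau$, and $NbN\subset(A^{20}\cap\ker\tau)\,b$ for $b\in B$. So (1) follows from \eqref{eq:sub}.

Suppose that $t\in\ker\tau\setminus F$ has a large centralizer. Then $\gen{H,t}$ is abelian and has a large centralizer. Since $H\cap\ker\tau=F$, it has greater rank than $H$ if $t$ has infinite order, and a greater torsion subgroup otherwise. This contradicts the choice of $H$ and proves (3).

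Suppose that $|N|$ is small. For $t\in N$, the conjugates $btb^{-1}$ with $b\in B$ lie in $A^{12}\cap\ker\tau$. By \eqref{eq:sub} their number is small. This number is $[B:\Cent(t)]$, so $\Cent(t)$ is large, and $t\in F$ by (3). Hence $N\subset F$.

All commutators of elements of $B$ lie in $N$, and $F$ is central in $\Cent(H)$. So the commutator subgroup of $\Lambda=\gen B$ is central and has order at most $n$. Consequently all $n!$-th powers in $\Lambda$ are central, and the center has finite index. By (P3), the torsion subgroup of $\Lambda$ has order at most $n$, and the quotient by it is free abelian of rank at most $n$. Thus $\Lambda$ has $2n$ generators, and its center has index at most $(n!)^{2n}$. As $\Lambda$ is large, its center is a large abelian subgroup. This contradiction proves (2).
\end{proof}

\begin{proposition}\label{prop:comm}
Let $A$ be a near-group with $|A|\to\infty$, and measure dimension with respect to $A$. There is a nontrivial free abelian subgroup $H<\gen A$ with $\dim[A:H]=0$ that is commensurated by every element almost normalizing $A$.
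\end{proposition}

\begin{proof}
Let ``small'' mean ``of dimension at most $0$''. Suppose that no abelian subgroup is large. Then the sets $B,N$ of Lemma \ref{lem:stop} form a normal pair, and Corollary \ref{cor:central} contradicts part (3) of that lemma. So there is a large abelian subgroup $H$.

Replacing $H$ by $\gen{A^2\cap H}$ does not change $[A:H]$. Passing further to a subgroup of index at most $n$, we may assume that $H$ is free abelian and contained in $\gen A$. Among the large subgroups with these two properties, choose $H$ of minimal rank. It is nontrivial because $\dim A=1$.

If $g$ almost normalizes $A$, then by \eqref{eq:index}
\[
[A:gHg^{-1}]=[Ag:H]\le|AgA^2|/|A^2\cap H| ,
\]
and the right side has dimension $0$. So $H\cap gHg^{-1}$ is large. By minimality it has the same rank as $H$, which means that $g$ commensurates $H$.
\end{proof}

\section{Conclusion}

Both theorems are proved by contradiction. The counterexamples may come from different pairs $(X_i,G_i)$ sharing the integer $n$ of Lemma \ref{lem:P}, so the constants depend only on that integer.

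\begin{proof}[Proof of Theorem \ref{thm:product}]
Suppose that symmetric sets $A_i$ satisfy the hypothesis and that $|A_i^3|<|A_i|^{1+1/i}$. Since $\gen{A_i}$ is infinite, $|A_i^3|\ge|A_i|+1$, and hence $|A_i|\to\infty$. So $A$ is a near-group, and each of its elements almost normalizes it. By Proposition \ref{prop:comm}, for $\omega$-almost all $i$ the group $\gen{A_i}$ commensurates one of its nontrivial free abelian subgroups. This contradicts the hypothesis.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Replacing $A$ by $A\cup A^{-1}\cup\{1\}$ replaces $K$ by at most an absolute power of $K$ \cite[Lemma 3.4]{Ta}. So we may assume that $A$ is symmetric. If the theorem fails, there are $A_i$ and $K_i\ge2$ such that $|A_i^3|\le K_i|A_i|$ and $[A_i:H]>K_i^{\,i}$ for every abelian subgroup $H$.

Let ``small'' now mean ``at most a fixed power of $K$'', and take $B$, $N$ and $F$ from Lemma \ref{lem:stop}. Measure dimension with respect to $N$. Since $|N|$ is not small, $|N|\to\infty$ and $\dim K=0$. Hence $N$ is a near-group, and every element of $S=B\cup N$ almost normalizes it. Proposition \ref{prop:comm} gives a nontrivial free abelian subgroup $H<\gen N$ with $\dim[N:H]=0$ that is commensurated by $\Gamma=\gen S$. Let
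\[
\pi:\Gamma\to\Isom(\R^k)<\mathrm{GL}_{n+1}(\mathbb C)
\]
be the homomorphism of Lemma \ref{lem:flat}.

As $B\subset S\subset A^8$, the ratio $|S^5|/|S|$ is small. By the covering lemma, $S^4$ is covered by a small number of left translates of $S^2$. Theorem \ref{thm:linear}, applied to $\pi(S^2)$, gives a subgroup $\Lambda<\Gamma$ such that $\pi(\Lambda)$ is nilpotent and $[S:\Lambda]$ is small. Then $\dim[N:H\cap\Lambda]=0$, so $H\cap\Lambda$ contains an element $t\ne1$. Its image $\pi(t)$ is the translation by some vector $v$.

Let $g\in\Lambda$, and let $U$ be the linear part of $\pi(g)$. Nilpotency gives $(U-1)^sv=0$ for some $s$. As $U$ is orthogonal, $Uv=v$, that is, $\pi(gtg^{-1})=\pi(t)$. Since $g$ commensurates $H$, we have $gt^qg^{-1}\in H$ for some $q\ge1$. Since $\pi$ is injective on $H$, it follows that $g$ commutes with $t^q$.

For each $i$, choose one exponent $q$ that works for all $g$ in the finite set $B^2\cap\Lambda$. By \eqref{eq:index}, the ratio $|A|/|B^2\cap\Lambda|$ is small, so $\Cent(t^q)$ is large. But $t^q$ lies in $\gen N$ and has infinite order. This contradicts Lemma \ref{lem:stop}(3).
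\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:manifolds}]
The action of $\pi_1(M)$ on $X=\widetilde M$ satisfies (b). Suppose that $\gen A$ commensurates one of its subgroups $\Z^k$, $k\ge1$. By Lemma \ref{lem:flat}, it preserves a closed convex set $\R^k\times Y$.

In the first case $\gen A$ is cocompact, so the distance to this set is bounded. Since geodesics in $X$ extend, the set is all of $X$, and $X$ has a Euclidean factor. In the second case the set is a single geodesic, and $\gen A$ is cyclic. Both conclusions are excluded, so Theorem \ref{thm:product} applies to each of the sets $A,A^3,A^9,\dots$.
\end{proof}

\end{document}
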